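\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\E{{\mathbb E}}
\newcommand\p{{\mathbb P}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\LL{{\mathbb L}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}

\begin{document}

\title{On the strong invariance principle with optimal rates for associated sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X_i)_{i\in\Z}$ be a strictly stationary sequence of centered associated random variables. We prove that the hypotheses of Newman's central limit theorem, finite variance and summable covariances, imply Strassen's strong invariance principle, and hence the law of the iterated logarithm. For every $p>2$, we also obtain the Koml\'os--Major--Tusn\'ady rate $o(n^{1/p})$ under a single covariance condition. It reduces to $\E|X_0|^p<\infty$ for independent variables and to $\sum_k k^{p-2}\Cov(X_0,X_k)<\infty$ for bounded ones, and it is optimal in both cases. The proofs use truncation and blocking, together with a coupling lemma that involves only smooth test functions. For $p>2$, the sequence is cut into independent pieces, and the effect of each cut is compensated by an independent variable with prescribed moments.
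\end{abstract}

\noindent{\it MSC2020 subject classifications:} 60F17; 60F15; 60G10; 60E15

\section{Introduction}

Let $(X_i)_{i\in\Z}$ be a strictly stationary sequence of centered real random variables with $0<\E X_0^2<\infty$. Throughout the paper the sequence is {\it associated} in the sense of Esary, Proschan and Walkup \cite{EPW}: any two bounded, coordinatewise nondecreasing functions of finitely many $X_i$ have a nonnegative covariance. Set
\[
S_n=\sum_{i=1}^nX_i\,,\quad c(k)=\Cov(X_0,X_k)\,,\quad u(n)=\sum_{|k|\ge n}c(k)\,,\quad \sigma^2=\sum_{k\in\Z}c(k)\,.
\]
Newman \cite{Ne} proved the central limit theorem, and Newman and Wright \cite{NW} its functional form, under the sole condition
\begin{equation}\label{C2}
\sigma^2<\infty\,.
\end{equation}
We are interested in the almost sure approximation of $S_n$ by $\sigma W_n$, where $W$ is a standard Brownian motion. For independent variables, the error can be made $o(\sqrt{n\log\log n})$ by Strassen's theorem \cite{St}. If $X_0\in\LL^p$ with $p>2$, it can be made $o(n^{1/p})$ by the theorems of Koml\'os, Major and Tusn\'ady \cite{KMT} and Major \cite{Ma}. Under association, the closest results that we know of are the following.
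\begin{itemize}
\item Laws of the iterated logarithm are due to Dabrowski \cite{Da}, Dabrowski and Dehling \cite{DD}, Bulinski \cite{Bu} and Li and Wang \cite{LW}. To our knowledge, each of them requires a rate of convergence for $u(n)$ or for $\Var(S_n)/n$.
\item Yu \cite{Yu} proved a strong invariance principle when $X_0$ has a moment of order larger than $2$ and $u(n)$ decays exponentially.
\item Balan \cite{Ba} and Bulinski and Shashkin \cite{BS06} extended Yu's theorem to random fields, and Shashkin \cite{Sh} allowed a power decay of $u(n)$. For sequences, these results give an error $O(n^{1/2-\epsilon})$ with some small $\epsilon>0$.
\end{itemize}
This leaves two questions open. Is \eqref{C2} enough for the law of the iterated logarithm and for Strassen's theorem? Can one reach the rates $o(n^{1/p})$, and under which decay of the covariances? Berkes, Liu and Wu \cite{BLW} obtained these rates for functions of independent innovations, by conditioning on some of the innovations. An associated sequence comes with no such representation, and association is not preserved by conditioning.

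We answer both questions. Theorem \ref{Th1} gives Strassen's theorem under \eqref{C2}. Theorem \ref{Th2} gives the rate $o(n^{1/p})$, for every $p>2$, under a weighted version of \eqref{C2}. Proposition \ref{opt} shows that this condition is optimal. We do not treat random fields or logarithmic rates.

Our starting point is the method by which Cuny, Dedecker and Merlev\`ede \cite{CDM} prove a maximal inequality for random fields under $\LL^1$-projective criteria. For a deviation of size $x$, they truncate at a level $M$ and form blocks of volume about $x/M$, as Rio \cite[Chapter 6]{Rio} does for mixing sequences. The dependence between non-adjacent blocks is then bounded directly by the dependence coefficients. What remains is handled by a third-moment inequality, proved by dyadic induction as in \cite{MP}. Here covariances replace their projective coefficients. We use a dyadic induction on a truncated third moment for Theorem \ref{Th1}. For Theorem \ref{Th2}, we use their balance between truncation level and block size at all levels simultaneously (Proposition \ref{FN}).

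Two more tools turn these estimates into couplings. Lemma \ref{coupling} reduces the coupling of two paths to the comparison of smooth test functions. The principle goes back to Yurinskii \cite{Yur}, and Gou\"ezel \cite{Go} also adds a smooth noise before coupling. Our noise is built on a binary tree, as in \cite{DNPR}, so that the loss is only logarithmic. The second tool is in Section \ref{SecProof}. Deleting the gaps between blocks does not give rates better than $n^{1/4}$, so we replace each gap by an independent variable whose moments account for its interaction with its neighbours. The expansion used there is of the Stein--Tikhomirov type \cite{Ti}. Independent variables with matched moments were used for transport distances in the central limit theorem by Bobkov \cite{Bo} and by Liu and Austern \cite{LA}.

We end with some notation and standard facts. Let $S(I)=\sum_{i\in I}X_i$ and $S_n^*=\max_{k\le n}|S_k|$. Since $c(k)\ge0$, we have $\Var S(I)\le\sigma^2|I|$. The notation $a\ll b$ means $a\le Cb$, where $C$ depends only on the law of the sequence and on fixed exponents. We fix a nondecreasing $C^\infty$ function $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\varphi_t(x)=(x\wedge t)\vee(-t)$, and for a centered variable $V$ let $[V]_t=\varphi_t(V)-\E\varphi_t(V)$. Then $\Var[V]_t\le\Var V$ and, for $s\ge1$,
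\begin{equation}\label{trunc}
\|[V]_t\|_s\le2\||V|\wedge t\|_s\,,\qquad \|V-[V]_t\|_s\le2\|(|V|-t)_+\|_s\,.
\end{equation}
Independent variables are associated, and so are nondecreasing functions of associated variables \cite{EPW}. Let $Z=(Z_i)$ be a square integrable associated vector, and let $f$ and $g$ be Lipschitz in the $i$th coordinate with constants $\alpha_i$ and $\beta_i$. Then (see \cite{Ne} or \cite[Chapter 1]{BS07})
\begin{equation}\label{cov}
|\Cov(f(Z),g(Z))|\le\sum_{i,j}\alpha_i\beta_j\Cov(Z_i,Z_j)\,.
\end{equation}
Under \eqref{C2}, the maximal inequality of \cite{NW} gives
\begin{equation}\label{NWi}
\p\big(S_n^*\ge x+\sigma\sqrt{2n}\big)\le2\,\p(|S_n|\ge x)\,,\qquad x>0\,.
\end{equation}
Newman's theorem states that the sums over finitely many consecutive blocks of length $q$, divided by $\sqrt q$, converge jointly in law to independent ${\mathcal N}(0,\sigma^2)$ variables. By \eqref{trunc}, this remains true after applying $[\,\cdot\,]_t$ to each sum, provided that $t/\sqrt q\to\infty$.

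All our couplings are between laws on Polish spaces. They can therefore be glued together on an extension of the original probability space, and we do so without further comment.

\section{The Strassen invariance principle}

\subsection{The result under Newman's condition}

\begin{theorem}\label{Th1}
Assume \eqref{C2}. On an extension of the probability space, there exists a standard Brownian motion $W$ such that
\[
S_n-\sigma W_n=o\big(\sqrt{n\log\log n}\big)\quad\text{almost surely.}
\]
\end{theorem}

\begin{remark}
It follows that $\limsup_n S_n/\sqrt{2n\log\log n}=\sigma$ almost surely, and that Strassen's functional law of the iterated logarithm holds.
\end{remark}

\subsection{Two comparison lemmas}

The next two lemmas serve for both theorems. They are proved in the appendix.

Let $(E_L)_{L\ge L_0}$ be a partition of the positive integers into consecutive intervals, with $|E_L|=2^{h_L}$ for integers $h_L\to\infty$. Let $\tau_L>0$. For $a\in E_L$, put $\tau(a)=\tau_L$ and $K(a)=(h_L+1)^3$. For a real sequence $y=(y_a)_{a\ge1}$, put
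\[
|y|_L=\max_{b\in E_L}\Big|\sum_{a\in E_L,\,a\le b}y_a\Big|\,.
\]
A bounded $C^\infty$ function $F$ of finitely many coordinates of $y$ is called {\it admissible} if, for all $k\ge0$ and all indices $b,a_1,\dots,a_k$,
\begin{equation}\label{adm}
|\partial_b\partial_{a_1}\cdots\partial_{a_k}F|\le\frac{\Gamma_k}{\tau(b)}\prod_{i=1}^k\frac{K(a_i)}{\tau(a_i)}\,.
\end{equation}
Here the $\Gamma_k$ are numerical constants, fixed in the proof of the following lemma.

\begin{lemma}\label{coupling}
Let $Y$ and $Y^*$ be two random sequences such that $|\E F(Y)-\E F(Y^*)|$ is bounded uniformly over admissible $F$. Then they can be coupled so that $|Y-Y^*|_L=o(\tau_L)$ almost surely.
\end{lemma}

\begin{lemma}\label{decoupling}
Let $I,I'$ be disjoint finite subsets of $\Z$, and let $T>0$. Let $U=(U_1,U_2)$, where $U_1$ and $U_2$ are functions of $(X_i)_{i\in I}$ that are bounded by $T$ and $1$-Lipschitz in each $X_i$. Let $G(v,x)$, $v\in\R^2$, $x\in\R^{I'}$, be smooth in $v$. Assume that, for $|\alpha|\le4$, the function $T^{|\alpha|}\partial_v^\alpha G$ is bounded and $\beta_j$-Lipschitz in $x_j$ for each $j\in I'$. If $U^*$ is a copy of $U$ independent of $(X_i)$, then
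\[
\big|\E G(U,(X_j)_{j\in I'})-\E G(U^*,(X_j)_{j\in I'})\big|\ll\frac1T\sum_{i\in I}\sum_{j\in I'}\beta_j\,c(j-i)\,.
\]
\end{lemma}

We call the set of integers in $(2^L,2^{L+1}]$ the $L$th {\it epoch}. In both proofs $\tau_L$ is the desired rate at time $2^L$, up to a constant. It grows geometrically, so it is enough to construct $W$ such that
\begin{equation}\label{aim}
\max_{2^L<k\le2^{L+1}}\big|S_k-S_{2^L}-\sigma(W_k-W_{2^L})\big|=o(\tau_L)\quad\text{almost surely.}
\end{equation}

\subsection{Proof of Theorem \ref{Th1}}

For $L\ge L_0=16$, set
\[
n=2^L,\qquad t=\sqrt n\,,\qquad \tau_L=\sqrt{n\log L}\,,\qquad m=2^{L-\lceil3\log_2L\rceil}\,,
\]
so that $L^3\le n/m\le2L^3$. The dependence of $n,t,m$ on $L$ is left implicit. Define
\[
\epsilon_L=\frac nm\,\E\min\Big(\frac{|S_m|}t,\frac{|S_m|^3}{t^3}\Big)\,,\qquad
e_L=\epsilon_L+\sum_{k\ge1}c(k)\,\frac{n\min(1,k/m)}{\tau_L\max(\tau_L,\sqrt k)}\,.
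\]

\noindent{\it 1. The series $\sum_Le_L$ converges.} Let $\psi$ be the even $C^2$ function with $\psi(0)=0$ and $\psi''(x)=(1-||x|-1|)_+$. It is comparable to $\min(|x|,|x|^3)$. Let $U,U'$ be centered and square integrable, and let $H(x,y)=\Cov({\bf 1}_{U>x},{\bf 1}_{U'>y})$. We have
\[
\psi(U+U')-\psi(U)-\psi(U')=\iint\psi''(x+y)({\bf 1}_{U>x}-{\bf 1}_{0>x})({\bf 1}_{U'>y}-{\bf 1}_{0>y})\,dx\,dy\,.
\]
The expectation of this quantity equals $\iint\psi''(x+y)H(x,y)\,dx\,dy$, plus the value that it would have if $U$ and $U'$ were independent. Since $\psi''$ is $1$-Lipschitz, the quantity is at most $U\psi'(U')+U^2|U'|$. The value in the independent case is therefore at most $\E U^2\,\E|U'|$.

Let $H_j\ge0$ be the function $H$ of the pair $(S_{2^j},S_{2^{j+1}}-S_{2^j})$. We have shown that
\[
\E\psi\Big(\frac{S_{2^{j+1}}}t\Big)\le2\,\E\psi\Big(\frac{S_{2^j}}t\Big)+\frac{\sigma^32^{3j/2}}{t^3}+\frac1{t^2}\iint\psi''\Big(\frac{x+y}t\Big)H_j(x,y)\,dx\,dy\,.
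\]
Iterating, and using $n=t^2$, we get
\begin{equation}\label{dyadic}
\epsilon_L\ll t^2\,\E\psi\Big(\frac{X_0}t\Big)+L^{-3/2}+\sum_{j\ge0}2^{-j}\iint\psi''\Big(\frac{x+y}t\Big)H_j(x,y)\,dx\,dy\,.
\end{equation}
Since $\psi''(x)\le|x|{\bf 1}_{|x|\le2}$, we have $\sum_L\psi''(w2^{-L/2})\le7$ for every real $w$. Integrating twice gives $\sum_L2^L\psi(w2^{-L/2})\le4w^2$. Moreover, by Hoeffding's covariance identity,
\[
\sum_{j\ge0}2^{-j}\iint H_j=\sum_{j\ge0}\Big(\frac{\Var S_{2^{j+1}}}{2^{j+1}}-\frac{\Var S_{2^j}}{2^j}\Big)\le\sigma^2\,.
\]
Summing \eqref{dyadic} over $L$ thus gives $\sum_L\epsilon_L<\infty$.

It remains to check that the sum over $L$ of the coefficients of $c(k)$ in $e_L$ is bounded uniformly in $k$. The terms with $2^L\le k$ are at most $\sqrt{2^L/k}$, so their sum is bounded. Let $L_1$ be the first $L\ge L_0$ with $2^L>k$. The other terms contribute at most
\[
\frac1{\log L_1}\sum_{j\ge0}\min\big(1,2(L_1+j)^32^{-j}\big)\ll1\,.
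\]
Hence $\sum_Le_L<\infty$. We can therefore choose integers $h_L\ge0$ such that
\begin{equation}\label{hL}
h_L\to\infty\,,\qquad2^{h_L}\le L\,,\qquad\sum_L2^{h_L}e_L<\infty\,.
\end{equation}

\noindent{\it 2. The coupling.} Divide the $L$th epoch into $2^{h_L}$ blocks of equal length. Number the blocks of all epochs from left to right as $B_1,B_2,\dots$, and let $E_L$ be the set of numbers used in the $L$th epoch. Divide each block further into intervals $J$ of length $m$, and put $V_J=[S(J)]_t$. Let the $G_J$ be independent centered Gaussian variables, independent of $(X_i)$, with $\Var G_J=\Var V_J$. Set
\[
Y_a=\sum_{J\subset B_a}V_J\,,\qquad Y_a^*=\sum_{J\subset B_a}G_J\,.
\]
By \eqref{trunc},
\begin{equation}\label{tr1}
\E\sum_{a\in E_L}|S(B_a)-Y_a|\le2t\epsilon_L\,.
\end{equation}

Let $F$ be admissible. In $\E F(Y)$, we replace the $V_J$ by the $G_J$ one at a time, from left to right. Let $J$ lie in the $L$th epoch. We first replace $V_J$ by an independent copy, using Lemma \ref{decoupling} with $U=(V_J,0)$ and $T=2\tau_L$. If $i\in J$ and $j=i+k$ lies to the right of $J$, in the epoch $L'$, then $\tau_{L'}\ge\max(\tau_L,\sqrt k)$. By \eqref{adm}, the cost of this replacement is
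\[
\ll(h_L+1)^{12}\sum_{i\in J}\ \sum_{k\ge1:\,i+k\notin J}\frac{c(k)}{\tau_L\max(\tau_L,\sqrt k)}\,.
\]
We then replace the independent copy by $G_J$. By Taylor's formula, this costs $\ll(h_L+1)^6\tau_L^{-3}\E|V_J|^3$. For given $k$ and $J$, there are $\min(k,m)$ indices $i\in J$ with $i+k\notin J$. Summing over $J$ and using \eqref{hL}, we obtain
\[
|\E F(Y)-\E F(Y^*)|\ll\sum_L(h_L+1)^{12}e_L<\infty\,.
\]
By Lemma \ref{coupling}, we may assume that $|Y-Y^*|_L=o(\tau_L)$ almost surely.

Let $\sigma_L^2=\Var V_J/m\le\sigma^2$. By Newman's theorem and Fatou's lemma, $\sigma_L\to\sigma$. Adding independent Brownian bridges, we construct a standard Brownian motion $W$ such that, for $a\in E_L$, $Y_a^*$ is $\sigma_L$ times the increment of $W$ over $B_a$. By the law of the iterated logarithm for $W$, replacing $\sigma_L$ by $\sigma$ causes an error $o(\tau_L)$. Together with \eqref{tr1} and $\sum_L\epsilon_L<\infty$, this proves \eqref{aim} when $k$ is restricted to the endpoints of the blocks.

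\medskip

\noindent{\it 3. Fluctuations inside the blocks.} Fix $\delta>0$, let $a\in E_L$, and let $b=n2^{-h_L}$ be the length of $B_a$. Applying the replacements of Step 2 to $F(y)=\chi(|y_a|/(\delta\tau_L)-1)$ gives
\[
\p(|Y_a|\ge2\delta\tau_L)\le\p(|Y_a^*|\ge\delta\tau_L)+C_\delta e_L\,.
\]
By \eqref{NWi} and \eqref{tr1}, for $L$ large enough,
\[
\p(S_b^*\ge4\delta\tau_L)\le2\,\p(|S_b|\ge3\delta\tau_L)\le4\exp\Big(-\frac{\delta^22^{h_L}\log L}{2\sigma^2}\Big)+C'_\delta e_L\,.
\]
By \eqref{hL}, the right-hand side multiplied by $2^{h_L}$ is summable. By the Borel--Cantelli lemma, the largest oscillation of $(S_k)$ over a block of the $L$th epoch is $o(\tau_L)$ almost surely. The same holds for $W$, by the reflection principle. This proves \eqref{aim}. $\square$

\section{The Koml\'os--Major--Tusn\'ady rates}

\subsection{A weighted covariance condition}

For $p>2$, let $f_p(x)=x+x|x|^{p-2}$.

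\begin{theorem}\label{Th2}
Let $p>2$. Assume that $X_0\in\LL^p$ and that
\begin{equation}\label{Cp}
\sum_{k\in\Z}(1+|k|)^{p-2}\Cov(f_p(X_0),X_k)<\infty\,.
\end{equation}
On an extension of the probability space, there exists a standard Brownian motion $W$ such that
\[
S_n-\sigma W_n=o(n^{1/p})\quad\text{almost surely.}
\]
\end{theorem}

Since $f_p(x)-x$ is nondecreasing, \eqref{Cp} implies
\begin{equation}\label{Cpb}
\sum_{k\ge1}k^{p-2}c(k)<\infty\,.
\end{equation}

\begin{remark}
For independent variables, the hypotheses reduce to $X_0\in\LL^p$, which is necessary by the Borel--Cantelli lemma. For bounded variables, \eqref{Cp} is equivalent to \eqref{Cpb}, by \eqref{cov}. If $\p(|X_0|>x)\ll x^{-s}$ for some $s>p$, then \eqref{Cp} follows from
\[
\sum_{k\ge1}k^{p-2}c(k)^{(s-p)/(s-2)}<\infty\,.
\]
Indeed, for $M\ge1$, applying \eqref{cov} to $f_p\circ\varphi_M$ gives
\[
\Cov(f_p(X_0),X_k)\ll M^{p-2}c(k)+\E\big(|X_0|^{p-1}|X_k|{\bf 1}_{|X_0|>M}\big)\,.
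\]
The last term is at most $2\E(|X_0|^p{\bf 1}_{|X_0|>M})\ll M^{p-s}$, and it remains to optimize in $M$. In particular, under Yu's hypotheses ($X_0\in\LL^s$ and exponential decay of $u(n)$), the rate $o(n^{1/p})$ holds for every $p\in(2,s)$.
\end{remark}

\subsection{Examples}

We first show that the decay required in \eqref{Cpb} cannot be weakened.

\begin{proposition}\label{opt}
Let $p>2$, and let $(a_k)_{k\ge0}$ be a positive, convex and summable sequence with $\sum_kk^{p-2}a_k=\infty$. There exists a bounded, centered, strictly stationary associated sequence with $c(k)\le a_k$ for all $k\ge0$, such that for every coupling with a standard Brownian motion $W$,
\[
\limsup_{n\to\infty}n^{-1/p}|S_n-\sigma W_n|=\infty\quad\text{almost surely.}
\]
\end{proposition}

\noindent{\bf Proof of Proposition \ref{opt}.} Choose $\lambda\in(0,1]$ with $\lambda a_0<1$. Let $(\ell_i)_{i\in\Z}$ be independent nonnegative integer-valued variables with $\p(\ell_i>k)=\lambda(a_k-a_{k+1})$, so that $\E(\ell_0-k)_+=\lambda a_k$. Say that $i$ covers $j$ if $0\le j-i<\ell_i$. Let $Z_j$ be the indicator that $j$ is covered, and let $X_j=Z_j-\E Z_j$. These variables are nondecreasing functions of the $\ell_i$, hence associated, and $\E Z_0\le\lambda a_0<1$.

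For $k\ge0$, the indicator $Z_k'$ that $k$ is covered by some $i>0$ is independent of $Z_0$. Therefore $c(k)\le\E(Z_k-Z_k')\le\lambda a_k$.

Since $\sum_kk^{p-2}\E(\ell_0-k)_+\ll\E\ell_0^p$, we have $\E\ell_0^p=\infty$. Fix $A>0$ and let $w_n=\lceil An^{1/p}\rceil$. Almost surely $\ell_n>w_n$ for infinitely many $n$, and for these $n$ we have $S_{n+w_n}-S_n=(1-\E Z_0)w_n$. On the other hand, $W_{n+w_n}-W_n=O(\sqrt{w_n\log n})=o(n^{1/p})$ almost surely. The upper limit in the statement is thus at least $A(1-\E Z_0)/2$, and $A$ is arbitrary. $\square$

\medskip

As a second example, consider the nearest-neighbour ferromagnetic Ising model on $\Z^d$, $d\ge4$, at its critical temperature and without external field. Let $X_i$ be the spin at $(i,0,\dots,0)$. This sequence is associated by the FKG inequality, and the infrared bound gives $c(k)\ll k^{2-d}$ (see \cite{DC} for both facts). Theorem \ref{Th2} then gives the rate $o(n^{1/p})$ for every $p\in(2,d-1)$.

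\section{Proof of Theorem \ref{Th2}}\label{SecProof}

We use the following theorem of Sakhanenko \cite{Sa} (see also \cite{Shao}). Let $\rho>2$, and let $\eta_1,\dots,\eta_N$ be independent centered variables in $\LL^\rho$. They can be coupled with independent centered Gaussian variables $\eta_a'$, with $\Var\eta_a'=\Var\eta_a$, so that
\begin{equation}\label{Sak}
\E\max_{b\le N}\Big|\sum_{a\le b}(\eta_a-\eta_a')\Big|^\rho\le C_\rho\sum_{a\le N}\E|\eta_a|^\rho\,,
\end{equation}
where $C_\rho$ depends only on $\rho$.

\medskip

\noindent{\it 1. Blocks and truncation.} Let $r\ge2$ be the integer such that $r<2p-2\le r+1$. In the $L$th epoch, set
\[
t=\tau_L=2^{L/p},\qquad q=\lceil t\rceil\,,\qquad m=2^{\lfloor3L/(2p)\rfloor},\qquad N=2^{h_L}=2^L/m\,.
\]
Thus $m$ is of order $t^{3/2}$ and $N$ is of order $t^{p-3/2}$. We consider only $L\ge L_0$, with $L_0$ large enough. Let $\beta=\sum_{k>q}\min(k,m)c(k)$. By \eqref{Cpb}, $\beta\ll\max(q^{3-p},m^{3-p})$. Hence, with $\kappa=\min(1,p-2)/2$,
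\begin{equation}\label{small}
N\big(t^{1-p}+\beta t^{-2}\big)\ll t^{-\kappa}\,.
\end{equation}
Let $\psi_\rho(x)=\min(x^2,x^\rho)$. Corollary \ref{FNcor} of the appendix, with $\rho=4p$ and with $\rho=2p-2$, gives
\begin{equation}\label{eps}
\sum_L\epsilon_L<\infty\,,\quad\text{where }\epsilon_L=N\,\E\psi_{4p}(S_m^*/t)\,,
\end{equation}
and
\begin{equation}\label{momq}
\E\psi_{2p-2}(S_q^*/t)\ll t^{1-p}\,.
\end{equation}

Divide the $L$th epoch into $N$ blocks of length $m$. Number the blocks as $B_1,B_2,\dots$, and define $E_L$ as before. Split $B_a$ into an initial interval $I_a$ of length $m-(2r+1)q$, followed by $2r+1$ intervals $I_{a,-r},\dots,I_{a,r}$ of length $q$. Put
\[
M_a=[S(I_a)]_t\,,\qquad V_{a,j}=[S(I_{a,j})]_t\,,
\]
\[
A_a=M_a+\sum_{j<0}V_{a,j}\,,\qquad R_a=\sum_{j>0}V_{a,j}\,,\qquad Y_a=A_a+V_{a,0}+R_a\,,
\]
and $R_0=0$. All these variables are $O(t)$ and $1$-Lipschitz in each $X_i$. The sequence will be cut at the intervals $I_{a,0}$. They lie inside the blocks, so that near a cut a test function depends on the variables only through one sum.

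By \eqref{trunc}, $\E\sum_{a\in E_L}|S(B_a)-Y_a|\ll t\epsilon_L$. Also $N\p(S_m^*>\delta t)\le\epsilon_L/\psi_{4p}(\delta)$ for every $\delta>0$. By \eqref{eps}, the truncation error and the oscillations of $(S_k)$ inside the blocks are therefore $o(t)$ almost surely. The oscillations of any Brownian motion inside the blocks are $O(\sqrt{mL})=o(t)$. To prove \eqref{aim}, it is thus enough to construct independent standard Gaussian variables $\gamma_a$ such that
\begin{equation}\label{aim2}
|Y-\sigma\sqrt m\,\gamma|_L=o(t)\quad\text{almost surely.}
\end{equation}

\noindent{\it 2. The variable that replaces a gap.} Fix $a\in E_L$ and write $V_j=V_{a,j}$. By \eqref{trunc} and \eqref{momq}, and since $|V_j|\le2t$,
\begin{equation}\label{momV}
\|V_j\|_{2p-2}\ll\sqrt q\,,\qquad t^{-r-1}\E|V_j|^{r+1}\ll t^{1-p}\,.
\end{equation}
Let $D_0=V_0$, and $D_i=V_i+V_{-i}$ for $1\le i\le r$. For $1\le k\le r$ and $0\le i<r$, define
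\begin{equation}\label{defP}
P_{0,k}=\frac{D_0^k}{k!}\,,\qquad
P_{i+1,k}=\sum_{j=1}^{k-1}\frac{P_{i,k-j}D_{i+1}^j-\E(P_{i,k-j})(D_1+\dots+D_{i+1})^j}{j!}\,.
\end{equation}
The following properties follow by induction on $i$. The variable $P_{i,k}$ is a polynomial in $D_0,\dots,D_i$, and it vanishes if $k\le i$. It is $O(t^k)$, and it is $O(t^{k-1})$-Lipschitz in each $X_j$. Finally, by H\"older's inequality,
\begin{equation}\label{normP}
\|P_{i,k}\|_{(r+1)/k}\ll\|V_0\|_{r+1}^k\,.
\end{equation}
Set $\mu_k=k!\sum_{i=0}^{r-1}\E P_{i,k}$ for $1\le k\le r$. In particular,
\begin{equation}\label{mu2}
\mu_1=0\,,\qquad\mu_2=\E D_0^2+2\,\E(D_0D_1)\,.
\end{equation}
We claim that, for $L$ large enough, there is a random variable $\zeta_a$ such that
\begin{equation}\label{zeta}
|\zeta_a|\ll\sqrt q\qquad\text{and}\qquad\E\zeta_a^k=\mu_k\quad\text{for }1\le k\le r\,.
\end{equation}

By homogeneity, $\mu_k/(\sigma\sqrt q)^k$ is a fixed polynomial in the mixed moments, of order at most $r$, of the variables $D_i/(\sigma\sqrt q)$. By Newman's theorem, these variables converge jointly in law to independent Gaussian variables, the first of which is standard. The mixed moments converge too, by \eqref{momV} and because $r<2p-2$. When the $D_i$ are independent, \eqref{defP} gives $\E P_{1,k}=0$, and then $\E P_{i,k}=0$ for all $i\ge1$ by induction. Hence $\mu_k/(\sigma\sqrt q)^k$ tends to the $k$th standard Gaussian moment as $L\to\infty$.

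The Gauss--Hermite quadrature provides $r+1$ distinct points with positive weights that reproduce the Gaussian moments of orders $0,\dots,r$. The linear map from weights to moments is a Vandermonde matrix, so it is invertible. Every sufficiently close moment vector is therefore realized by positive weights on the same points. This proves \eqref{zeta}.

\medskip

\noindent{\it 3. Making one cut.} For $a\ge1$, let $(R_{a-1}^*,A_a^*)$ be a copy of $(R_{a-1},A_a)$. We take these pairs, the variables $\zeta_a$ and the sequence $(X_i)$ to be mutually independent, and we set
\[
Y_a^*=A_a^*+\zeta_a+R_a^*\,.
\]
Let $Y^{(0)}=Y$ and, for $a\ge1$,
\[
Y^{(a)}=(Y_1^*,\dots,Y_{a-1}^*,\,A_a^*+\zeta_a+R_a,\,Y_{a+1},Y_{a+2},\dots)\,.
\]
We shall prove that, for admissible $F$ and $a\in E_L$,
\begin{equation}\label{cut}
|\E F(Y^{(a-1)})-\E F(Y^{(a)})|\ll K\big(t^{1-p}+\beta t^{-2}\big)\,,\qquad\text{where }K=L^{3(r+4)}\,.
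\end{equation}

Condition on $(R_{b-1}^*,A_b^*,\zeta_b)_{b<a}$, and let $Z=(Y_b)_{b>a}$. Then
\[
F(Y^{(a-1)})=\Psi(R_{a-1},A_a+V_0+R_a,Z)\,,\qquad F(Y^{(a)})=\Psi(R_{a-1}^*,A_a^*+\zeta_a+R_a,Z)\,,
\]
where $\Psi$ is obtained from $F$ by freezing the first $a-2$ coordinates and translating the next one. (For $a=1$, $\Psi$ does not depend on its first argument.) We only use derivatives of $\Psi$ of order $k\in[1,r+4]$ in which at most one differentiation concerns $Z$. By \eqref{adm}, they are $O(Kt^{-k})$.

We first replace $V_0$ by $\zeta_a$. Consider the random function $g(x)=\Psi(R_{a-1},M_a+x,Z)$. Put $U_i=D_i+\dots+D_r$ and $U_{r+1}=0$. We have to compare $\E g(U_0)$ with $\E g(U_1+\zeta_a)$. For $0\le i\le r$, let
\[
Q_i=\sum_{k=1}^r\E\big(P_{i,k}\,g^{(k)}(U_{i+1})\big)\,,
\]
so that $Q_r=0$. By Taylor's formula and \eqref{momV},
\begin{equation}\label{T0}
\E g(U_0)=\E g(U_1)+Q_0+O(Kt^{1-p})\,.
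\end{equation}
Let $0\le i<r$. We expand both $g^{(k)}(U_{i+1})$ and $g^{(k)}(U_1)$ around $U_{i+2}$, to order $r-k$. The increments are $D_{i+1}$ and $D_1+\dots+D_{i+1}$ respectively. We multiply the first expansion by $P_{i,k}$ and the second by $\E P_{i,k}$, subtract, take expectations and sum over $k$. By \eqref{defP}, the terms of positive order add up to $Q_{i+1}$. The remainders are $O(Kt^{1-p})$, by \eqref{momV} and \eqref{normP}. Thus
\begin{equation}\label{Ti}
Q_i-\sum_{k=1}^r\E(P_{i,k})\,\E g^{(k)}(U_1)=Q_{i+1}+\sum_{k=1}^r\Cov\big(P_{i,k},g^{(k)}(U_{i+2})\big)+O(Kt^{1-p})\,.
\end{equation}
Now $P_{i,k}$ depends only on the variables indexed by $\bigcup_{|j|\le i}I_{a,j}$. The variable $g^{(k)}(U_{i+2})$ does not depend on those indexed by $\bigcup_{|j|\le i+1}I_{a,j}$, and it is $O(Kt^{-k-1})$-Lipschitz in each of the others. By \eqref{cov} and \eqref{Cpb}, each covariance in \eqref{Ti} is, in absolute value,
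\[
\ll Kt^{-2}\,q\sum_{j>q}c(j)\ll Kt^{1-p}\,.
\]
Summing \eqref{Ti} over $i$ and using \eqref{T0}, we get
\[
\E g(U_0)=\E g(U_1)+\sum_{k=1}^r\frac{\mu_k}{k!}\,\E g^{(k)}(U_1)+O(Kt^{1-p})\,.
\]
By \eqref{zeta}, $\E g(U_1+\zeta_a)$ has the same expansion, because $(\sqrt q/t)^{r+1}\ll t^{1-p}$. Hence
\begin{equation}\label{cut1}
\big|\E\Psi(R_{a-1},A_a+V_0+R_a,Z)-\E\Psi(R_{a-1},A_a+\zeta_a+R_a,Z)\big|\ll Kt^{1-p}\,.
\end{equation}

It remains to replace $U=(R_{a-1},A_a)$ by its independent copy. The pair $U$ depends on at most $2m$ consecutive variables to the left of $I_{a,0}$, and $(R_a,Z)$ depends only on variables to the right of $I_{a,0}$. The number of pairs of such indices at distance $k$ is at most $\min(k,2m){\bf 1}_{k>q}$. We apply Lemma \ref{decoupling} conditionally on $\zeta_a$, with $T$ a constant multiple of $t$ and $\beta_j\ll K/t$. The cost is $O(K\beta t^{-2})$. With \eqref{cut1}, this proves \eqref{cut}.

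If $F$ depends only on the first $b$ coordinates, then $\E F(Y^{(b)})=\E F(Y^*)$. So \eqref{cut} and \eqref{small} give
\[
|\E F(Y)-\E F(Y^*)|\ll\sum_LL^{3(r+4)}2^{-\kappa L/p}<\infty\,.
\]
By Lemma \ref{coupling}, we may now couple $Y$ and $Y^*$ so that
\begin{equation}\label{YY}
|Y-Y^*|_L=o(t)\quad\text{almost surely.}
\end{equation}

\noindent{\it 4. Gaussian approximation.} The variables $\eta_a=R_{a-1}^*+A_a^*+\zeta_a$ are independent and centered, and $Y_a^*-\eta_a=R_a^*-R_{a-1}^*$. By \eqref{trunc}, \eqref{eps} and \eqref{zeta},
\[
\sum_Lt^{-4p}\sum_{a\in E_L}\big(\E|R_a^*|^{4p}+\E|\eta_a|^{4p}\big)<\infty\,.
\]
In particular $|Y^*-\eta|_L=o(t)$ almost surely. Let $v_a=\Var\eta_a$. We apply \eqref{Sak} with $\rho=4p$, independently in each epoch. This gives independent standard Gaussian variables $\gamma_a$ such that, with $\eta_a'=\sqrt{v_a}\,\gamma_a$,
\begin{equation}\label{Yeta}
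|Y^*-\eta'|_L=o(t)\quad\text{almost surely.}
\end{equation}

We finally compare $v_a$ with $\sigma^2m$. For the first index of $E_L$, we only use $v_a\ll m$. For the other indices, $R_{a-1}+A_a$ is a sum of $2r+1$ truncated sums, over consecutive intervals of total length $m-q$. Let $e=\|(S_m^*-t)_+\|_2$, so that $Ne^2\le t^2\epsilon_L$. Each of the sums involved has $\LL^2$-norm at most $\sigma\sqrt m$, and truncation changes it by at most $2e$ in $\LL^2$. By \eqref{mu2},
\[
v_a=\Var S_{m-q}+\Var S_q+4\Cov(S_q,S_{2q}-S_q)+O(e\sqrt m)\,.
\]
Write $\Var S_n=n\sigma^2-w(n)$, where $w(n)=2\sum_{k\ge1}\min(k,n)c(k)$. Then
\[
v_a=m\sigma^2-\big(w(m-q)-w(q)\big)-2\big(w(2q)-w(q)\big)+O(e\sqrt m)=m\sigma^2+O(\beta+e\sqrt m)\,.
\]
Since $\sigma^2\ge\E X_0^2>0$ and $\beta\le m\sigma^2$, it follows that $(\sqrt{v_a}-\sigma\sqrt m)^2\ll\beta+e^2$. By Doob's inequality and \eqref{small},
\[
t^{-2}\,\E|\eta'-\sigma\sqrt m\,\gamma|_L^2\ll t^{-2}\big(m+N\beta+Ne^2\big)\ll t^{-\kappa}+\epsilon_L\,.
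\]
This is summable in $L$, so $|\eta'-\sigma\sqrt m\,\gamma|_L=o(t)$ almost surely. With \eqref{YY} and \eqref{Yeta}, this proves \eqref{aim2}. $\square$

\section{Appendix}

\subsection{A Fuk--Nagaev inequality}

\begin{proposition}\label{FN}
Under the hypotheses of Theorem \ref{Th2}, there is a nonincreasing function $\Lambda\ge0$ with $\int_0^\infty x^{p-3}\Lambda(x)\,dx<\infty$ and the following property. For every integer $\nu\ge1$, there is a constant $C$ such that, for all $n\ge1$ and $x>0$,
\[
\p(S_n^*>Cx)\le C\Big(\frac n{x^2}\Big)^\nu+C\,\frac{n\Lambda(x)}{x^2}\,.
\]
\end{proposition}

\begin{corollary}\label{FNcor}
Under the same hypotheses, let $\rho>p$ and $\psi_\rho(x)=\min(x^2,x^\rho)$. There is a summable sequence $(\delta_L)$ such that, for all $n\ge1$, $L\ge1$ and $t=2^{L/p}$,
\[
\E\psi_\rho(S_n^*/t)\ll(n/t^2)^{\rho/2}+nt^{-p}\delta_L\,.
\]
\end{corollary}

\noindent{\bf Proof of Proposition \ref{FN}.} Let $g_0=\varphi_1$, and $g_l=\varphi_{2^l}-\varphi_{2^{l-1}}$ for $l\ge1$. These functions are nondecreasing, so the variables $X_{i,l}=g_l(X_i)-\E g_l(X_i)$ are associated. Moreover $X_i=\sum_lX_{i,l}$ in $\LL^2$. Put $c_l(k)=\Cov(X_{0,l},X_k)\ge0$. For every $J$, the function $2^{p-2}f_p-\sum_{l\le J}2^{l(p-2)}g_l$ is nondecreasing. Hence \eqref{Cp} implies
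\begin{equation}\label{layers}
\sum_{l\ge0}\sum_{k\in\Z}\big(2^l(1+|k|)\big)^{p-2}c_l(k)<\infty\,.
\end{equation}
Let $\theta_l=2^{l(p-2)/2}$, and define
\[
\Theta(x)=\sum_{l,k}c_l(k){\bf 1}_{2^l(1+|k|)>x}\,,\qquad\Lambda(x)=\sum_{l\ge0}\theta_l^{-1}\,\Theta\Big(\frac x{l+1}\Big)\,.
\]
Then $\Theta\le\Lambda$. By \eqref{layers}, we have $\int_0^\infty x^{p-3}\Lambda(x)\,dx<\infty$ and $\sum_kc_l(k)\ll\theta_l^{-2}$.

We may assume that $x^2\ge n$ and, since $\Lambda$ is nonincreasing, that $x=2^J$ for an integer $J\ge0$. The levels above $J$ are handled by Chebyshev's inequality, because
\begin{equation}\label{top}
\Var\Big(\sum_{i=1}^n\sum_{l>J}X_{i,l}\Big)\le n\sum_{l>J}\sum_kc_l(k)\le n\Theta(x)\,.
\end{equation}

For $l\le J$, divide $\{1,\dots,n\}$ into consecutive intervals $I$ of length $q_l=x2^{-l}$, the last one being possibly shorter. Call each pair $(I,l)$ a cell, and attach to it the variable $\xi=\sum_{i\in I}X_{i,l}$. We add these variables one at a time, by increasing level, and from left to right within a level. Let $\pi(s)$ be the maximum of $\p(|T|>sx)$ over all the partial sums $T$ so obtained, including the last one. Since $\Var T\le n\sigma^2$, we have $\pi(1)\ll n/x^2$. We claim that
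\begin{equation}\label{rec}
\pi(s+1)\ll\frac n{x^2}\big(\pi(s-27)+\Lambda(x)\big)\qquad\text{for }s\ge28\,.
\end{equation}
By iteration, this gives $\pi(28\nu)\ll(n/x^2)^\nu+n\Lambda(x)/x^2$. The proposition then follows from \eqref{top} and \eqref{NWi}.

To prove \eqref{rec}, fix a cell $(I,l)$, with variable $\xi$, and let $T$ be the sum over the preceding cells. Let $\hat I$ be the union of $I$ and of its neighbouring intervals at level $l$. Among the terms $X_{j,l'}$ that make up $T$, let $R$ be the sum of those with $j\in\hat I$, and let $R'$ be the sum of those with ${\rm dist}(j,\hat I)\le q_{l'}/(l+1)$. For each $j$, the terms present in $T$ add up to at most $2^{l+1}$ in absolute value, and $|X_{j,l'}|\le2^{l'+1}$. Therefore
\[
|\xi|\le2x\,,\qquad|R|\le6x\,,\qquad|R'|\le6x+\sum_{l'=0}^l\frac{2q_{l'}}{l+1}\,2^{l'+1}=10x\,.
\]
Let $\chi_s(w)=\chi(|w|/x-s)$. We have $|\chi_s''(w)|\ll x^{-2}{\bf 1}_{|w|>sx}$, so Taylor's formula gives
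\[
\big|\chi_s(T+\xi)-\chi_s(T)-\xi\chi_s'(T-R)\big|\ll x^{-2}\big(\xi^2+|\xi R|\big){\bf 1}_{|T|>(s-6)x}\,.
\]
Put $\omega(w)=\min(\theta_lw^2,6x|w|)$. By distinguishing whether $|R|\le\theta_l|\xi|$ or not, we see that $\xi^2+|\xi R|\le2\omega(\xi)+\theta_l^{-1}R^2$. Hence
\[
\big(\xi^2+|\xi R|\big){\bf 1}_{|T|>(s-6)x}\le2\,\omega(\xi)\chi_{s-17}(T-R)+\theta_l^{-1}R^2\chi_{s-17}(T-R')\,.
\]
The functions $\omega$ and $w\mapsto\min(w^2,36x^2)$ are $12x$-Lipschitz, and $\chi_{s-17}$ is $O(1/x)$-Lipschitz. Both $\E\chi_{s-17}(T-R)$ and $\E\chi_{s-17}(T-R')$ are at most $\pi(s-27)$. We apply \eqref{cov} to the associated pairs $(\xi,T-R)$ and $(R,T-R')$. Since $\xi$ is centered, we obtain
\begin{multline}\label{step}
x^2\,\big|\E\chi_s(T+\xi)-\E\chi_s(T)\big|\ll\Cov(\xi,T-R)+\theta_l^{-1}\Cov(R,T-R')\\
+\big(\theta_l\,\E\xi^2+\theta_l^{-1}\,\E R^2\big)\pi(s-27)\,.
\end{multline}
All covariances between the $X_{j,l'}$ are nonnegative. Consequently,
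\begin{align*}
\Cov(\xi,T-R)&\le|I|\sum_{|k|>q_l}c_l(k)\,,\\
\Cov(R,T-R')&\le|\hat I|\sum_{l'\le l}\ \sum_{|k|>q_{l'}/(l+1)}c_{l'}(k)\le|\hat I|\,\Theta\Big(\frac x{l+1}\Big)\,,\\
\theta_l\,\E\xi^2+\theta_l^{-1}\,\E R^2&\le\theta_l|I|\sum_kc_l(k)+\theta_l^{-1}|\hat I|\sigma^2\ll\theta_l^{-1}|\hat I|\,.
\end{align*}
At each level, $\sum_I|\hat I|\le3n$. Summed over all cells, the three terms on the right of \eqref{step} are thus $\ll n\Theta(x)$, $\ll n\Lambda(x)$ and $\ll n\pi(s-27)$ respectively. Since $\chi_s(0)=0$ and $\chi_s(w)=1$ for $|w|>(s+1)x$, this proves \eqref{rec}. $\square$

\medskip

\noindent{\bf Proof of Corollary \ref{FNcor}.} Apply Proposition \ref{FN} with $\nu>\rho/2$. Then
\begin{align*}
\E\psi_\rho(S_n^*/t)&\ll\int_0^\infty\psi_\rho(x/t)\,\p(S_n^*>Cx)\,\frac{dx}x\\
&\ll\int_0^\infty\Big(\frac xt\Big)^\rho\min\Big(1,\frac n{x^2}\Big)^\nu\,\frac{dx}x+nt^{-p}\delta_L\,,
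\end{align*}
where
\[
\delta_L=\int_0^\infty x^{p-3}\Lambda(x)\min\big((x/t)^{\rho-p},(t/x)^{p-2}\big)\,dx\,.
\]
The first integral is $\ll(n/t^2)^{\rho/2}$. The sum over $L$ of the minimum in $\delta_L$ is bounded uniformly in $x$, so $\sum_L\delta_L<\infty$. $\square$

\subsection{Proofs of the comparison lemmas}

\noindent{\bf Proof of Lemma \ref{coupling}.} Fix a $C^\infty$ probability density $\varrho$ supported in $[-1,1]$, and set $\Gamma_k=(\max_{0\le j\le k}\|\varrho^{(j)}\|_1)^k$. Let ${\mathcal D}_L$ be the family of intervals obtained from $E_L$ by repeated halving, including $E_L$ and the singletons. Take independent variables $\omega_I$, $I\in\bigcup_L{\mathcal D}_L$, with density $\varrho$, independent of $Y$ and $Y^*$. With $\lambda_L=\tau_L/(h_L+1)^2$, define a random sequence $Z$ by
\[
\sum_{a\in E_L,\,a\le b}Z_a=\lambda_L\sum_{I\in{\mathcal D}_L,\,I\ni b}\omega_I\,,\qquad b\in E_L\,.
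\]
Each $b$ lies in $h_L+1$ intervals, so
\begin{equation}\label{noise}
|Z|_L\le\tau_L/(h_L+1)=o(\tau_L)\,.
\end{equation}

Fix $L_1$. On the coordinates indexed by $\bigcup_{L\le L_1}E_L$, consider the bounded metric
\[
d_{L_1}(y,y')=\sum_{L\le L_1}\min\big(1,|y-y'|_L/\tau_L\big)\,.
\]
Let $\Phi$ be $1$-Lipschitz for this metric. We check that $F(y)=\E\Phi(y+Z)$ is admissible.

For $a\in E_L$, the set $\{b\in E_L:b\ge a\}$ is a disjoint union of at most $h_L+1$ intervals of ${\mathcal D}_L$. Adding $s$ to $y_a$ has the same effect on $y+Z$ as adding $s/\lambda_L$ to the corresponding $\omega_I$. After a change of variables, derivatives in $y$ therefore fall on the joint density of the $\omega_I$. More precisely, $\partial_{a_1}\cdots\partial_{a_k}F(y)$ is the integral of $\Phi(y+Z)$ against a signed measure that does not depend on $y$ and has total variation at most $\Gamma_k\prod_iK(a_i)/\tau(a_i)$. Since $\Phi$ is $1/\tau(b)$-Lipschitz in $y_b$, \eqref{adm} follows.

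Let $C$ be the bound in the hypothesis. By the Kantorovich--Rubinstein theorem, for each $L_1$ there is a coupling of the laws of $Y+Z$ and $Y^*+Z$ under which $d_{L_1}$ has expectation at most $C$. These couplings have fixed marginals, so they form a tight family for the product topology. The functions $d_{L_1}$ are bounded, continuous and nondecreasing in $L_1$. Hence, under any limit point, $\sup_{L_1}d_{L_1}$ has expectation at most $C$.

By gluing, we obtain a space carrying a copy $(Y,Z)$ of the first pair and a copy $(Y^*,Z^*)$ of the pair $(Y^*,Z)$, such that
\[
\sum_L\min\big(1,|Y+Z-Y^*-Z^*|_L/\tau_L\big)<\infty\quad\text{almost surely.}
\]
The lemma follows from \eqref{noise}. $\square$

\medskip

\noindent{\bf Proof of Lemma \ref{decoupling}.} Let $\widetilde G(v,x)=\chi(2-|v_1|/T)\chi(2-|v_2|/T)G(v,x)$. This function equals $G$ for $v\in[-T,T]^2$ and vanishes for $v\notin[-2T,2T]^2$. Put $H=\partial_{v_1}^2\partial_{v_2}^2\widetilde G$. By Leibniz's rule, $H$ is $O(T^{-4}\beta_j)$-Lipschitz in $x_j$. Taylor's formula in each of the two variables gives
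\[
G(U,x)=\int_{[-2T,2T]^2}(U_1-v_1)_+(U_2-v_2)_+H(v,x)\,dv\,,
\]
and the same holds for $U^*$. The difference to be estimated is therefore
\[
\int_{[-2T,2T]^2}\Cov\big((U_1-v_1)_+(U_2-v_2)_+\,,\,H(v,(X_j)_{j\in I'})\big)\,dv\,.
\]
The first argument of the covariance is $6T$-Lipschitz in each $X_i$, $i\in I$, and the square has area $16T^2$. The result follows from \eqref{cov}. $\square$

\end{document}
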